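\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{tcolorbox}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{open}[theorem]{Open problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\restate}[2]{\medskip\noindent{\bf #1 (restated).} {\sl #2}\medskip}

\title{Near-optimal weight reduction in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that shortens the weights of a linear function without changing its sign on any short integer vector. Given $x\in\R^n$ and $N$, it finds $w\in\Z^n$ that has the same sign as $x$ on every integer vector of length at most $N$, and whose entries have $(n-1)\log N+o(n^2)$ bits. The bound of Frank and Tardos from 1987 is $n(n+2)\log N+4n^3$. Our first term is optimal, and we prove that the second is governed by how well shortest lattice vectors can be approximated. One consequence is a kernel for KNAPSACK on $n$ items with $o(n^3)$ bits, down from $O(n^4)$.

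The algorithm rests on lattice reduction, and we state it in terms of inference from comparison queries, the idea behind the linear decision trees of Kane, Lovett and Moran. We show that a small set of vectors whose comparisons infer all of the exponentially many signs can be found in polynomial time.
\end{abstract}

\section{Introduction}

Many algorithms and reductions begin by replacing the numbers in their input with shorter ones. For KNAPSACK, for threshold functions, and for integer programs with bounded variables, this step is a special case of one geometric task.

\paragraph{The weight-reduction problem.}
Let $n\ge2$ and $N\ge1$ be integers, let $\|\cdot\|$ be the Euclidean norm, and put
\[
H_N:=\{h\in\Z^n:\|h\|\le N\}.
\]
Call $x,w\in\R^n$ \emph{$N$-equivalent} if $\sign\ip{x,h}=\sign\ip{w,h}$ for all $h\in H_N$. In geometric terms, they lie in the same cell of the hyperplane arrangement defined by $H_N$. The task is to find, for given $x$ and $N$, a short \emph{integer} vector that is $N$-equivalent to $x$.

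Cramer's rule shows that one of length $(nN)^{O(n)}$ always exists \cite{MTT61,EHK23}. That proof looks at all of $H_N$, which is exponentially large. The question we study is how close to this bound one can get in time $\poly(n,\log N)$.

\paragraph{Linear queries.}
Our algorithm reads $x$ only through \emph{linear queries}: it names an integer vector $c$ and is told $\sign\ip{x,c}$. Writing down $c$ counts towards the running time. The algorithm therefore applies to arbitrary real weights, and on rational weights it runs in polynomial time on a Turing machine.

\paragraph{Lattice problems.}
Let $\lambda_1(L)$ be the length of a shortest nonzero vector of a lattice $L$. A \emph{$\gamma$-SVP algorithm} takes a basis of a rational lattice $L$ of rank at most $n$ and returns a nonzero vector of $L$ of length at most $\gamma\lambda_1(L)$. In the decision problem \emph{$\alpha$-GapSVP} we are given an integer lattice $L$ of rank $n$ and an integer $\ell\geq1$, and must distinguish $\lambda_1(L)\le\ell$ from $\lambda_1(L)>\alpha\ell$.

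\subsection{Results}

We state the algorithm's guarantee, the sense in which it is optimal, and some consequences. The inference statements behind them follow in Section~\ref{sec:framework}. Logarithms are to base $2$.

\subsubsection{Weight reduction}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $N$ and linear queries to $x\in\R^n$, runs in time $\poly(n,\log N)$ and outputs a vector $w\in\Z^n$ that is $N$-equivalent to $x$ and satisfies
\[
\|w\|\le 2^{O(n^2\log\log n/\log n)}\,N^{n-1}.
\]
\end{theorem}

Frank and Tardos \cite{FT87} proved that weight reduction is possible in polynomial time. Their algorithm preserves the signs of all integer vectors of $\ell_1$-norm less than $N$, a subset of $H_N$, and guarantees
\[
\|w\|_\infty\le 2^{4n^3}N^{n(n+2)}.
\]
It has become the standard tool for removing the dependence of a running time or a kernel size on the magnitude of the weights \cite{GLS88,EKMR17}. To our knowledge, the orders $n^3$ and $n^2$ of its two exponents have not been improved in polynomial time. The smaller bounds of Muroga, Toda and Takasu \cite{MTT61} and of Eisenbrand et al.\ \cite{EHK23} are existential. Fournier and Koiran \cite{FK00} locate a real point in such arrangements with the help of an NP oracle. Theorem~\ref{thm:main} saves a factor of at least $n$ in the order of both exponents.

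\subsubsection{Optimality}

The power $N^{n-1}$ cannot be lowered, whatever the running time. Take $x_i=N^i$. The vectors $e_1$ and $e_{i+1}-(N-1)e_i$ belong to $H_N$ and are positive on $x$, so every $N$-equivalent integer vector has $w_n>(N-1)^{n-1}$. In particular, for $N\ge2^n$ the bit length in Theorem~\ref{thm:main} is optimal up to a factor $1+o(1)$.

What remains is the \emph{overhead}, meaning the least $g$ for which an algorithm guarantees $\|w\|\le(gN)^{n-1}$ for all $N$. We will see that a $\gamma$-SVP algorithm gives overhead $O(n\gamma)$. There is a converse.

\begin{theorem}\label{thm:hard}
Let $g$ be a nondecreasing function. Suppose that a polynomial-time algorithm, given $n\ge2$, $x\in\Z^n$ and $N$, finds an $N$-equivalent $w\in\Z^n$ with $\|w\|\le(g(n)N)^{n-1}$. Then $\alpha$-GapSVP can be solved in polynomial time for $\alpha=4\sqrt n\,g(n+1)$.
\end{theorem}

Thus, up to $\poly(n)$ factors, the best overhead in polynomial time lies between the best factors for the decision and search versions of the shortest vector problem. For both versions, the best factor we know of is $2^{O(n\log\log n/\log n)}$, which is the overhead in Theorem~\ref{thm:main}.

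This optimality has a limitation. The reduction uses large values of $N$, so it does not exclude a better algorithm designed only for small $N$. We return to this in Section~\ref{sec:open}.

\subsubsection{KNAPSACK and SUBSET-SUM}

A KNAPSACK instance has sizes $a_1,\dots,a_n$, profits $p_1,\dots,p_n$ and two bounds $A,P$. It asks for a set of items of total size at most $A$ and total profit at least $P$. The answer depends only on the signs of $(a,-A)$ and $(p,-P)$ on $\{0,1\}^n\times\{1\}$, and the same holds for SUBSET-SUM with one vector. Applying Theorem~\ref{thm:main} in dimension $n+1$ with $N=n+1$ gives the following.

\begin{theorem}\label{thm:knapsack}
An instance of KNAPSACK or SUBSET-SUM with $n$ items can be turned, in deterministic polynomial time, into an instance with the same solutions that takes $O(n^3\log\log n/\log n)$ bits.
\end{theorem}

Etscheid, Kratsch, Mnich and R\"oglin \cite{EKMR17} obtained kernels of $O(n^4)$ bits from the Frank--Tardos theorem. For SUBSET-SUM, hashing gives smaller randomized compressions \cite{HN10}, but hashing does not preserve inequalities. Kernels of $n^{2-\eps}$ bits for SUBSET-SUM would imply $\mathrm{NP}\subseteq\mathrm{coNP/poly}$; see \cite{JW21}.

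\subsubsection{Other applications}

\paragraph{Threshold functions.}
Any linear threshold function on $\{0,1\}^n$ can be rewritten in polynomial time with integer weights of $o(n^2)$ bits, where \cite{FT87} gives $O(n^3)$. The existential optimum is $\Theta(n\log n)$ \cite{MTT61,Has94}.

\paragraph{Integer programs.}
Suppose that $n$ integer variables range over $[-R,R]$. Every linear constraint, and a linear objective, can be replaced by one whose coefficients have $n\log R+o(n^2)$ bits, with no change to the feasible points or their order. The previous bound was $O(n^2\log R+n^3)$.

\paragraph{More time.}
For $2\le k\le n$, time $2^{O(k)}\poly(n,\log N)$ suffices for $(n-1)\log N+O(n^2\log k/k)$ bits. The choice $k=n$ reaches the existential bound in time $2^{O(n)}\poly(\log N)$, which is less than $|H_N|$ when $N$ is large.

\subsection{General framework}\label{sec:framework}

The notion we work with is due to Kane, Lovett, Moran and Zhang \cite{KLMZ17}, and was applied to integer vectors by Kane, Lovett and Moran \cite{KLM17}. For a finite set $S\subset\R^n$, the \emph{label queries} on $S$ are the linear queries with vectors in $S$, and the \emph{comparison queries} on $S$ are those with vectors in $S-S$.

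\begin{definition}[Inference \cite{KLMZ17,KLM17}]
The set $S$ \emph{infers} $h$ \emph{at} $x$ if $\sign\ip{x',h}=\sign\ip{x,h}$ for every $x'$ that answers all label and comparison queries on $S$ as $x$ does.
\end{definition}

\begin{definition}[Certificate]
A \emph{certificate of length $B$} for $x$ is a finite set of integer vectors, each of length at most $B$, that infers every $h\in H_N$ at $x$.
\end{definition}

The decision trees of \cite{KLM17} repeat one step: query a small set, discard everything it infers, and continue with the rest. There the set is a sample of the vectors not yet inferred. A pigeonhole argument puts a typical vector in the cone spanned by the sample and its sorted differences, and so half of the vectors are discarded. Carrying this out requires a list of the remaining vectors, so it takes exponential time.

Our algorithm has a similar loop and also infers through cones, but allows the queried vectors to be longer than those of $H_N$ by a factor $O(n\gamma)$. With this freedom the cone can be written down explicitly, and the remaining vectors never have to be listed, because they are confined to a subspace. From now on fix a $\gamma$-SVP algorithm, with $\gamma$ a positive integer, and let
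\[
B:=300\,n\gamma N.
\]
We call an algorithm \emph{efficient} if it is deterministic and runs in time $\poly(n,\log B)$, given linear queries to $x$ and calls to the $\gamma$-SVP algorithm. A \emph{short basis} of a subspace is a basis of integer vectors of length at most $B$.

\begin{theorem}\label{thm:round}
Given a short basis of a subspace $V$ of dimension $r\ge1$, one can efficiently find a short basis of a subspace $W\subsetneq V$, and a set $S$ of at most $2r-1$ integer vectors of length at most $B$, such that $S$ infers at $x$ every $h\in H_N\cap(V\setminus W)$.
\end{theorem}

Each application lowers the dimension, so $n$ applications infer everything.

\begin{theorem}\label{thm:cert}
One can efficiently find a certificate of length $B$ for $x$ with at most $n^2$ elements.
\end{theorem}

Once we have a certificate, any point that gives the same answers is $N$-equivalent to $x$, and we are free to choose a short one.

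\begin{theorem}\label{thm:weights}
Given a certificate $S$ of length $B$ for $x$, one can find in time $\poly(n,|S|,\log B)$, using linear queries, a vector $w\in\Z^n$ that is $N$-equivalent to $x$ and has $\|w\|\le(4B)^{n-1}$.
\end{theorem}

\begin{corollary}\label{cor:general}
One can efficiently find $w\in\Z^n$ that is $N$-equivalent to $x$ and satisfies
\[
\|w\|\le(1200\,n\gamma N)^{n-1}.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:weights} to the certificate from Theorem~\ref{thm:cert}.
\end{proof}

Theorem~\ref{thm:main} and the trade-off with $k$ follow by inserting the known SVP algorithms (Theorem~\ref{thm:svp}).

This also explains where the saving comes from. Frank and Tardos write $x$ as a combination of up to $n$ integer vectors on separated scales. Each of these has about $n^2$ bits per entry, and the bit lengths add up in the output. Our rounds produce only inequalities, with $O(n+\log N)$ bits per entry. The output is chosen once, at the end, and its size does not depend on the number of rounds.

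Two earlier uses of lattice reduction are close in spirit. Setting aside the directions in which a lattice is sparse is the mechanism of the integer-relation algorithm of H{\aa}stad, Just, Lagarias and Schnorr \cite{HJLS89}. Jiang \cite{Jia22} used short lattice vectors in place of simultaneous Diophantine approximation to save a factor of about $n$ in the oracle complexity of convex minimization.

\paragraph{Paper organization.}
Section~\ref{sec:prelim} collects the lattice tools. Theorem~\ref{thm:round} is proved in Section~\ref{sec:round}, Theorem~\ref{thm:cert} in Section~\ref{sec:cert}, Theorem~\ref{thm:weights} in Section~\ref{sec:weights}, and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}. Section~\ref{sec:open} lists the questions that remain.

\section{Preliminaries}\label{sec:prelim}

The following can be done in polynomial time on rational data \cite{GLS88,Sch86}: Gram--Schmidt orthogonalization, computing a lattice basis from generators, finding the integer solutions of a linear system, and finding a vertex of a nonempty pointed polyhedron. We also use that linearly independent integer vectors span a parallelepiped of volume at least $1$, since their Gram determinant is a positive integer.

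The next statement combines block reduction \cite{Sch87,GN08} with the exact algorithm of Micciancio and Voulgaris \cite{MV13}.

\begin{theorem}[\cite{Sch87,GN08,MV13}]\label{thm:svp}
For $2\le k\le n$ there is a deterministic $\gamma$-SVP algorithm with $\gamma=k^{O(n/k)}$ whose running time is $2^{O(k)}$ times a polynomial in the input size. In particular, $\gamma=2^{O(n\log\log n/\log n)}$ is achievable in polynomial time.
\end{theorem}

For a rational vector $y$ and a rational $t>0$ we use the norm
\[
\|v\|_t:=\sqrt{\|v\|^2+t^2\ip{y,v}^2}.
\]
It is the Euclidean length of $(v,t\ip{y,v})\in\R^{n+1}$, so lattice algorithms apply to it. It bounds both $\|v\|$ and $t|\ip{y,v}|$ from above. In the next two lemmas, orthogonality refers to this norm, and $\tilde b_1,\tilde b_2,\dots$ are the Gram--Schmidt vectors of $b_1,b_2,\dots$.

\begin{lemma}[Babai \cite{Bab86}]\label{lem:babai}
Let $b_1,\dots,b_k\in\Z^n$ be linearly independent, with $\|\tilde b_i\|_t\le\rho$ for all $i$. Given a rational vector $v$ in their span, one can find in polynomial time an integer combination $v'$ of them with $\|v-v'\|_t\le\rho\sqrt k/2$.
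\end{lemma}

\begin{proof}
For $i=k,\dots,1$, subtract from $v$ the integer multiple of $b_i$ that brings its coefficient along $\tilde b_i$ into $[-\frac12,\frac12]$. This leaves the coefficients along $\tilde b_{i+1},\dots,\tilde b_k$ unchanged. The vector that remains is $v-v'$.
\end{proof}

\begin{lemma}\label{lem:span}
Given a basis of a rational subspace $V$, along with $y$ and $t$, one can find, in polynomial time with calls to the $\gamma$-SVP algorithm, linearly independent $b_1,\dots,b_k\in V\cap\Z^n$, where $k\geq0$, such that:
\begin{itemize}
\item[(i)] $\|\tilde b_i\|_t\le2\gamma N$ and $\|b_i\|_t\le2\sqrt n\,\gamma N$ for all $i$;
\item[(ii)] their span contains every $h\in V\cap\Z^n$ with $\|h\|_t\le2N$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose the vectors one at a time. Let $U$ be the span of those chosen so far, say $b_1,\dots,b_k$. If $U=V$, stop. Otherwise let $\pi$ be the projection onto the orthogonal complement of $U$. As $U$ is spanned by integer vectors, $L=\pi(V\cap\Z^n)$ is a nonzero rational lattice. Run the $\gamma$-SVP algorithm on $L$, and write the result as $\pi(b)$ with $b\in V\cap\Z^n$.

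If $\|\pi(b)\|_t>2\gamma N$, stop. In this case $\lambda_1(L)>2N$, so every $h$ as in (ii) has $\pi(h)=0$ and lies in $U$.

Otherwise apply Lemma~\ref{lem:babai} to $b-\pi(b)\in U$, subtract the resulting integer vector from $b$, and call the difference $b_{k+1}$. Then $\tilde b_{k+1}=\pi(b)$, and
\[
\|b_{k+1}\|_t^2\le(2\gamma N)^2(1+k/4)\le n(2\gamma N)^2 .
\]
So (i) is maintained. It also keeps the chosen vectors short, so all computations involve numbers of polynomial size.
\end{proof}

The last lemma approximates the direction of $x$ within a subspace. It is the only place where a round needs queries with large coefficients.

\begin{lemma}\label{lem:approx}
Let $a_1,\dots,a_r$ be a short basis of $V$, suppose that $x$ is not orthogonal to $V$, and let $0<\eps\le1$ be rational. In time $\poly(n,\log B,\log(1/\eps))$ one can find a rational $y\in V$ with $1\le\|y\|\le2$ such that, for some $\theta>0$,
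\[
\bigl|\ip{y,v}-\theta\ip{x,v}\bigr|\le\eps\|v\|\qquad\text{for all }v\in V.
\]
\end{lemma}

\begin{proof}
Use comparisons to find $a\in\{\pm a_1,\dots,\pm a_r\}$ that maximizes $\ip{x,a}$. This maximum is positive. Let $z$ be the Euclidean projection of $x/\ip{x,a}$ onto $V$. Then $|\ip{z,a_i}|\le1$ for all $i$, and $\|z\|\ge1/B$ because $\ip{z,a}=1$.

Binary search with queries of the form $2^ka_i-ja$ determines each $\ip{z,a_i}$ to within $2^{-k}$. Let $z'\in V$ be the vector whose inner products with the $a_i$ are these estimates. The matrix with rows $a_i$ has $r$ singular values, each at most $nB$, and their product is at least $1$. The smallest is therefore at least $(nB)^{-n}$, and so $\|z'-z\|\le n(nB)^n2^{-k}$. Choose $k$ so that this is at most $\eps/(4B)$.

Now $\|z'\|\ge1/(2B)$. Hence a power of two $\beta$ with $1\le\beta\|z'\|\le2$ satisfies $\beta\le4B$. The vector $y=\beta z'$ is within $\eps$ of $\beta z$, which gives the lemma with $\theta=\beta/\ip{x,a}$.
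\end{proof}

\section{Inferring all but a subspace}\label{sec:round}

This section contains the proof of Theorem~\ref{thm:round}.

\restate{Theorem~\ref{thm:round}}{Given a short basis of a subspace $V$ of dimension $r\ge1$, one can efficiently find a short basis of a subspace $W\subsetneq V$, and a set $S$ of at most $2r-1$ integer vectors of length at most $B$, such that $S$ infers at $x$ every $h\in H_N\cap(V\setminus W)$.}

First query the basis. If every answer is $0$, the basis infers that $x$ vanishes on all of $V$, and we take $S$ to be the basis and $W=\{0\}$. Otherwise let $y$ and $\theta$ be given by Lemma~\ref{lem:approx} with
\[
\eps:=\frac1{B\,(2\gamma N)^n}.
\]

The idea is to stretch $V$ in the direction of $y$ until the short integer vectors no longer span it. The vectors of $H_N$ that are still short at that moment lie in a proper subspace. One step earlier the integer points were dense in $V$, and we use them to build a cone around all the other vectors of $H_N$.

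For $t=\frac12,1,2,4,\dots$ let $W_t$ be the span of the vectors returned by Lemma~\ref{lem:span}. By part (ii) of that lemma,
\begin{equation}\label{eq:left}
h\in H_N\cap V\ \text{ and }\ t\,|\ip{y,h}|\le N\quad\Longrightarrow\quad h\in W_t .
\end{equation}

\begin{claim}\label{claim:stop}
If $W_t=V$ then $t\le(2\gamma N)^n$.
\end{claim}

\begin{proof}
Let $b_1,\dots,b_r$ be the vectors that span $W_t$. Measured in $\|\cdot\|_t$, their parallelepiped has volume $\prod_i\|\tilde b_i\|_t\le(2\gamma N)^n$. Since $y\in V$, this volume equals the Euclidean one multiplied by $\sqrt{1+t^2\|y\|^2}\ge t$. The Euclidean volume is at least $1$.
\end{proof}

Let $t$ be the first value in the sequence with $W_t\ne V$. By Claim~\ref{claim:stop} it is found after $O(n\log B)$ trials. We set $W:=W_t$, which comes with a short basis by Lemma~\ref{lem:span}(i).

If $t=\frac12$, then \eqref{eq:left} applies to all of $H_N\cap V$ because $\|y\|\le2$, and we take $S=\emptyset$. Assume from now on that $t\geq1$, and put $s:=t/2$. Then $W_s=V$ and $\frac12\le s\le(2\gamma N)^n$. By \eqref{eq:left},
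\begin{equation}\label{eq:goal}
h\in H_N\cap(V\setminus W)\quad\Longrightarrow\quad s\,|\ip{y,h}|>N/2 .
\end{equation}

We now define $S$. Let $m:=\lceil\sqrt n\rceil$ and $\mu:=m\gamma N$. As $W_s=V$, Lemmas~\ref{lem:babai} and~\ref{lem:span} let us round any rational vector of $V$ to a vector of $V\cap\Z^n$ at distance at most $\mu$ in the norm $\|\cdot\|_s$.

Let $u:=y/(s\|y\|^2)$, so that $s\ip{y,u}=1$ and $\|u\|\le2$. Let $f_1,\dots,f_{r-1}$ be a rational basis of $V\cap y^\perp$ that is orthogonal in the Euclidean sense and has $1\le\|f_j\|\le2$. Every $v\in V$ can be written as
\begin{equation}\label{eq:expand}
v=s\ip{y,v}\,u+\sum_j\alpha_jf_j,\qquad\text{where}\quad\sum_j|\alpha_j|\le m\|v\| .
\end{equation}
Compute $p,q_1,\dots,q_{r-1}\in V\cap\Z^n$ with
\begin{equation}\label{eq:round}
\|p-8\mu\,u\|_s\le\mu,\qquad\|q_j-64m\mu\,f_j\|_s\le\mu,
\end{equation}
and let
\[
S:=\{p,\pm q_1,\dots,\pm q_{r-1}\}.
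\]
These vectors are short enough: $\|p\|\le17\mu$ and $\|q_j\|\le(128m+1)\mu$, and both bounds are at most $129m^2\gamma N\le B$ because $m^2\le2n$.

The next claim gives the answers to the relevant queries on $S$.

\begin{claim}\label{claim:answers}
We have $\ip{x,p}>0$, and $|\ip{x,q_j}|<\ip{x,p}$ for all $j$.
\end{claim}

\begin{proof}
From \eqref{eq:round} we get $s\ip{y,p}\ge7\mu$ and $s|\ip{y,q_j}|\le\mu$. Replacing $y$ by $\theta x$ changes each of these quantities by at most $s\eps B\le1\le\mu$. Hence $s\theta\ip{x,p}\ge6\mu$ and $s\theta|\ip{x,q_j}|\le2\mu$.
\end{proof}

These answers alone determine the signs in \eqref{eq:goal}. Geometrically, the cone spanned by $p$ and the differences $p\pm q_j$ contains each such $h$ or its negative.

\begin{claim}\label{claim:cone}
Suppose that $x'\in\R^n$ has $\ip{x',p}>0$ and $|\ip{x',q_j}|\le\ip{x',p}$ for all $j$. Then $\ip{x',h}>0$ for every $h\in V$ with $\|h\|\le N$ and $s\ip{y,h}>N/2$.
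\end{claim}

\begin{proof}
Put
\[
a:=\frac{\ip{x',p}}{8\mu}>0,\qquad\sigma:=\max\{|\ip{x',v}|:v\in V,\ \|v\|_s\le1\}.
\]
By \eqref{eq:round} and the hypothesis,
\[
|\ip{x',u}-a|\le\frac\sigma8,\qquad 8m\,|\ip{x',f_j}|\le a+\frac\sigma8 .
\]
Together with \eqref{eq:expand}, the second inequality shows that every $v\in V$ satisfies
\begin{equation}\label{eq:close}
\bigl|\ip{x',v}-s\ip{y,v}\ip{x',u}\bigr|\le\frac{\|v\|}8\Bigl(a+\frac\sigma8\Bigr).
\end{equation}

We first use \eqref{eq:close} to bound $\sigma$. If $\|v\|_s\le1$ then $\|v\|\le1$ and $s|\ip{y,v}|\le1$. Therefore $\sigma\le\frac98(a+\frac\sigma8)$, which gives $\sigma\le\frac{72}{55}a<2a$.

It follows that $\ip{x',u}\ge\frac34a$ and $a+\frac\sigma8\le\frac54a$. Applying \eqref{eq:close} to $h$ yields
\[
\ip{x',h}\ge\frac N2\cdot\frac{3a}4-\frac N8\cdot\frac{5a}4=\frac{7Na}{32}>0.\qedhere
\]
\end{proof}

To finish, let $h\in H_N\cap(V\setminus W)$. By \eqref{eq:goal}, after replacing $h$ by $-h$ if necessary, $s\ip{y,h}>N/2$. The vectors $p$ and $p\pm q_j$ are label and comparison queries on $S$, and by Claim~\ref{claim:answers} they are all positive on $x$. So every $x'$ that answers as $x$ does, including $x$ itself, satisfies the hypothesis of Claim~\ref{claim:cone} and has $\ip{x',h}>0$. Thus $S$ infers $h$ at $x$.

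All of $y,s,u$ and $f_j$ have $\poly(n,\log B)$ bits, so the construction is efficient. \qed

\section{Computing a certificate}\label{sec:cert}

Theorem~\ref{thm:cert} follows by repeating the step of the previous section.

\restate{Theorem~\ref{thm:cert}}{One can efficiently find a certificate of length $B$ for $x$ with at most $n^2$ elements.}

\begin{tcolorbox}
\begin{center}{\bf Certificate for $x$}\end{center}
Input: $N$, and linear queries to $x\in\R^n$\\
Output: a set $S\subset\Z^n$ that infers all of $H_N$ at $x$
\begin{enumerate}
\item[(1)] Let $V_0:=\R^n$ with its standard basis, $S:=\emptyset$ and $i:=0$.
\item[(2)] While $V_i\ne\{0\}$:
\begin{enumerate}
\item[(2.1)] Apply Theorem~\ref{thm:round} to $V_i$, obtaining a set $S_i$ and a subspace $V_{i+1}\subsetneq V_i$.
\item[(2.2)] Add $S_i$ to $S$, and increase $i$ by one.
\end{enumerate}
\item[(3)] Output $S$.
\end{enumerate}
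\end{tcolorbox}

\paragraph{Analysis.}
The dimensions of the $V_i$ strictly decrease. Hence there are at most $n$ rounds, and $|S|\le\sum_{r=1}^n(2r-1)=n^2$. Every round receives a short basis and returns a short basis, so the sizes of the numbers do not grow from round to round.

A nonzero $h\in H_N$ lies in $V_i\setminus V_{i+1}$ for some $i$, and then $S_i$ infers it at $x$. The queries on $S$ include those on $S_i$, so $S$ infers it as well. The zero vector is inferred by any set. \qed

\section{From a certificate to short weights}\label{sec:weights}

The proof of Theorem~\ref{thm:weights} is the classical vertex argument \cite{MTT61}, applied to the certificate instead of $H_N$.

\restate{Theorem~\ref{thm:weights}}{Given a certificate $S$ of length $B$ for $x$, one can find in time $\poly(n,|S|,\log B)$, using linear queries, a vector $w\in\Z^n$ that is $N$-equivalent to $x$ and has $\|w\|\le(4B)^{n-1}$.}

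Let $C$ consist of $S$, $S-S$ and the standard unit vectors. Its elements have length at most $2B$. Query all of them, and negate those on which $x$ is negative. Now $C=C_+\cup C_0$, where $x$ is positive on $C_+$ and zero on $C_0$. Consider the polyhedron
\[
P:=\{x'\in\R^n:\ \ip{x',c}\ge1\text{ for }c\in C_+,\quad\ip{x',c}=0\text{ for }c\in C_0\}.
\]
It contains a positive multiple of $x$, and it is pointed because $C$ spans $\R^n$. Any positive multiple of a point of $P$ answers the queries on $S$ as $x$ does, and is therefore $N$-equivalent to $x$.

Compute a vertex $v$ of $P$, together with $n$ linearly independent constraints that are tight at $v$. These form a system $Av=e$, where the rows of $A$ belong to $C$ and $e\in\{0,1\}^n$. Output
\[
w:=|\det A|\,v=\pm\operatorname{adj}(A)\,e\in\Z^n .
\]
The length of a column of $\operatorname{adj}(A)$ is the volume spanned by $n-1$ of the rows of $A$, which is at most $(2B)^{n-1}$ by Hadamard's inequality. Since $n\le2^{n-1}$, we get $\|w\|\le n(2B)^{n-1}\le(4B)^{n-1}$. \qed

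\section{Weight reduction approximates shortest vectors}\label{sec:hard}

We turn to Theorem~\ref{thm:hard}.

\restate{Theorem~\ref{thm:hard}}{Let $g$ be a nondecreasing function. Suppose that a polynomial-time algorithm, given $n\ge2$, $x\in\Z^n$ and $N$, finds an $N$-equivalent $w\in\Z^n$ with $\|w\|\le(g(n)N)^{n-1}$. Then $\alpha$-GapSVP can be solved in polynomial time for $\alpha=4\sqrt n\,g(n+1)$.}

We encode the lattice as the set of integer solutions of a single equation $\ip{x,h}=0$. A vector $w$ equivalent to $x$ then gives a second equation, which all short solutions satisfy. Either this equation is new, and the rank drops, or $x$ was short to begin with, and the lattice is dense. The encoding is a variant of a construction of Paz and Schnorr \cite{PS87}.

\begin{lemma}\label{lem:embed}
Let $M$ be an integer matrix with $r\ge1$ linearly independent columns. In polynomial time one can find a positive integer $T$, a matrix $A\in\Z^{(r+1)\times r}$ and a vector $x\in\Z^{r+1}$ such that:
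\begin{itemize}
\item[(i)] $\frac T2\|Mz\|\le\|Az\|\le2T\|Mz\|$ for all $z\in\R^r$;
\item[(ii)] $x^{\mathsf T}A=0$, $\ |x_1|=1$, and $\|x\|^2=\det(A^{\mathsf T}A)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be the sum of the absolute values of the entries of $M$. The singular values of $M$ are at most $F$ and their product is at least $1$, so $\|Mz\|\ge F^{-r}\|z\|$ for all $z$. Put $T:=2(r+1)F^r$.

Let $R$ be an upper triangular matrix with $R^{\mathsf T}R=M^{\mathsf T}M$. Its entries are, up to sign, square roots of rationals that can be computed by Gram--Schmidt orthogonalization. For $i\le j$ let $A_{ij}$ be an integer within $1$ of $TR_{ij}$. Let $A_{j+1,j}:=1$ for all $j$, and let the other entries of $A$ be $0$.

Each entry of $A$ is within $1$ of the corresponding entry of $TR$ with a zero row appended. Hence $\|Az\|$ differs from $T\|Rz\|=T\|Mz\|$ by at most $(r+1)\|z\|\le\frac T2\|Mz\|$. This proves (i).

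Let $x_i$ be $(-1)^i$ times the determinant of $A$ with row $i$ deleted. Then $x^{\mathsf T}A=0$, and $\|x\|^2=\det(A^{\mathsf T}A)$ by the Cauchy--Binet formula. Deleting the first row leaves an upper triangular matrix with ones on the diagonal, so $|x_1|=1$.
\end{proof}

\begin{tcolorbox}
\begin{center}{\bf GapSVP from weight reduction}\end{center}
Input: an integer lattice $L$ of rank $n$ and an integer $\ell\ge1$\\
Output: ``short'' or ``long''
\medskip

Start with $L':=L$, and repeat:
\begin{enumerate}
\item[(1)] Compute an LLL-reduced basis of $L'$ \cite{LLL82}. While the last basis vector has a Gram--Schmidt vector longer than $\ell$, delete it. If no vectors remain, output ``long''.
\item[(2)] Let $M$ be the matrix of the $r$ remaining vectors, and compute $T,A,x$ by Lemma~\ref{lem:embed}.
\item[(3)] Run weight reduction on $x$ with $N:=2T\ell$, obtaining $w\in\Z^{r+1}$.
\item[(4)] If $w^{\mathsf T}A=0$, output ``short''. Otherwise set $L':=\{Mz:z\in\Z^r,\ w^{\mathsf T}Az=0\}$.
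\end{enumerate}
\end{tcolorbox}

\paragraph{Analysis.}
Step (4) lowers the rank, so there are at most $n+1$ iterations. In an LLL-reduced basis every vector is at most $2^{r/2}$ times as long as the last Gram--Schmidt vector. After step (1), the columns of $M$ are therefore integer vectors of length at most $2^n\ell$. So every iteration takes time polynomial in the size of the original input.

\begin{claim}
If the output is ``long'' then $\lambda_1(L)>\ell$.
\end{claim}

\begin{proof}
We show that every vector of $L$ of length at most $\ell$ stays in the current lattice. In step (1), a lattice vector with a nonzero coefficient on the last basis vector is at least as long as the last Gram--Schmidt vector. So only vectors longer than $\ell$ are lost.

For step (4), suppose that $z\in\Z^r$ and $\|Mz\|\le\ell$. By Lemma~\ref{lem:embed}, the integer vector $h=Az$ has $\|h\|\le N$ and $\ip{x,h}=0$. Since $w$ is $N$-equivalent to $x$, also $\ip{w,h}=0$, and $Mz$ is kept.

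When the output is ``long'', the current lattice is $\{0\}$. So $L$ has no nonzero vector of length at most $\ell$.
\end{proof}

\begin{claim}
If the output is ``short'' then $\lambda_1(L)\le4\sqrt n\,g(n+1)\,\ell$.
\end{claim}

\begin{proof}
The matrix $A$ has rank $r$, so $w^{\mathsf T}A=0$ forces $w$ to be a multiple of $x$. Since $e_1\in H_N$ and $|x_1|=1$, the integer $w_1$ is nonzero, and so $\|x\|\le\|w\|$. Writing $g=g(n+1)$, we obtain
\[
\sqrt{\det(A^{\mathsf T}A)}=\|x\|\le(gN)^r .
\]
By Minkowski's theorem there is a nonzero $z\in\Z^r$ with $\|Az\|\le\sqrt r\,gN$. Then $Mz$ is a nonzero vector of $L$, and Lemma~\ref{lem:embed}(i) gives
\[
\|Mz\|\le\frac2T\,\sqrt r\,g\cdot2T\ell\le4\sqrt n\,g\,\ell.\qedhere
\]
\end{proof}

By the two claims, the algorithm says ``short'' whenever $\lambda_1(L)\le\ell$, and ``long'' whenever $\lambda_1(L)>4\sqrt n\,g(n+1)\,\ell$. This proves Theorem~\ref{thm:hard}. \qed

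\section{Further research}\label{sec:open}

Polynomial-time weight reduction now has the right dependence on $N$, and its overhead is tied to lattice approximation. Three questions are left.

\paragraph{Small coefficients.}
For threshold functions, where $N$ is about $\sqrt n$, weights of $O(n\log n)$ bits exist, and we find weights of $O(n^2\log\log n/\log n)$ bits. Theorem~\ref{thm:hard} says nothing about algorithms restricted to this range.

\begin{open}
Can every threshold function on $\{0,1\}^n$ be rewritten in polynomial time with weights of $n^{2-\eps}$ bits, for some constant $\eps>0$? If so, does this imply a better algorithm for a standard lattice problem?
\end{open}

\paragraph{Kernels.}
A kernel has more freedom than weight reduction. It may add items, and it has to preserve only the answer. Theorem~\ref{thm:knapsack} uses none of this freedom.

\begin{open}
Does KNAPSACK on $n$ items have a kernel of $n^{3-\eps}$ bits, for some constant $\eps>0$?
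\end{open}

\paragraph{Search and decision.}
Corollary~\ref{cor:general} uses an algorithm that finds short vectors, while Theorem~\ref{thm:hard} produces one that only detects them. An exact equivalence would follow from improving either direction.

\begin{open}
Does a polynomial-time algorithm for $\alpha$-GapSVP give polynomial-time weight reduction with overhead $\poly(n,\alpha)$?
\end{open}

\end{document}
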